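\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cC}{\mathcal C}\newcommand{\cL}{\mathcal L}\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}\newcommand{\cS}{\mathcal S}\newcommand{\cW}{\mathcal W}
\newcommand{\cM}{\mathcal M}\newcommand{\cA}{\mathcal A}\newcommand{\cG}{\mathcal G}
\newcommand{\bu}{\mathbf u}\newcommand{\be}{\mathbf e}
\DeclareMathOperator{\curl}{curl}\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\ad}{ad}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Downstream relaxation in an infinitely long nozzle]{Downstream relaxation of three dimensional steady flows in an infinitely long nozzle}
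\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the far-field behavior of a class of rotational steady Euler flows in three dimensional infinitely long nozzles with no continuous symmetry. The nozzle is the slab $\T\times[0,1]\times\R$ with arbitrary small localized Gevrey deformations of the walls. The incoming flow is parallel, has constant Bernoulli function, and turns with the height. We construct a smooth steady flow with this upstream state and prove that it converges uniformly to a parallel flow downstream.

The mechanism is nonlinear inviscid damping along the nozzle. In contrast with planar flows, the downstream state can differ from the upstream state even though the two ends of the nozzle are identical, and the vorticity need not converge strongly.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

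We study the steady incompressible Euler equations
\begin{equation}\label{euler}
\bu\cdot\nabla\bu+\nabla p=0,\quad \dv\bu=0\quad\text{in }\Omega,\qquad \bu\cdot\mathbf n=0\quad\text{on }\p\Omega,
\end{equation}
in the infinitely long nozzle
\[
\Omega=\{(x,y,t):\ x\in\T,\ t\in\R,\ h_0(x,t)<y<1+h_1(x,t)\},\qquad \T=\R/2\pi\mathbb Z.
\]
Here $t$ is the spatial coordinate along the nozzle. A nonvanishing solution has constant Bernoulli function $p+|\bu|^2/2$ exactly when it is a Beltrami field,
\begin{equation}\label{beltrami}
\curl\bu=(\alpha+g)\bu,\qquad \dv\bu=0,\qquad \bu\cdot\nabla g=0.
\end{equation}
We have written the proportionality factor as a constant $\alpha$ plus a function $g$.

\subsection{The far-field problem}
The nozzle problem, which goes back to Bers \cite{Bers}, asks for a flow with a given upstream state and for its behavior far downstream. Potential flows are understood in every dimension \cite{DXY}. For rotational flows the problem was solved in the plane by Xie--Xin \cite{XX} and under axial symmetry by Du--Duan \cite{DD}. There are extensions to large vorticity, stagnation points and contact discontinuities \cite{CHWX,LLSX,CDY,BY}. These works, most of which treat compressible fluids, use the symmetry to introduce a stream function and integrate the transport equations exactly.

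Without symmetry, rotational flows have been constructed in domains of finite length \cite{Alber,TX,CX,BW,Weng}. Beltrami flows with nonconstant factor have been constructed when the factor is carried along streamlines of bounded length \cite{KNW,EPS,WX}. We know of no result on the downstream state of a flow with nonconstant factor in an infinite nozzle without symmetry.

There is a structural reason for this gap. For slowly varying fields, \eqref{beltrami} reduces formally to the time-dependent two dimensional Euler equation, with $t$ as time and $\alpha+g$ as vorticity \cite{vB}. So the far-field problem contains a long time problem for an ideal fluid. For the two dimensional equation, relaxation to a shear flow was proved by Bedrossian--Masmoudi \cite{BM} near the Couette flow, by Ionescu--Jia \cite{IJ} in a channel, and near monotone shear flows in \cite{IJ2,MZ}; see also \cite{HIZ}. These theorems do not apply to \eqref{beltrami}, which is not an evolution equation. The velocity at a cross-section depends on $g$ both upstream and downstream of it.

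\subsection{The main theorem}
For $\alpha\in(0,1)$ and a small function $\gamma(y)$ let
\begin{equation}\label{parallel}
U[\gamma]:=\varrho\,(-\sin\Theta,0,\cos\Theta),\qquad \Theta(y):=\alpha y+\int_0^y\gamma,\qquad \varrho^{-1}:=\int_0^1\cos\Theta\,dy.
\end{equation}
This is a parallel solution of \eqref{beltrami} in the flat slab, with $g=\gamma$ and with flux independent of $\gamma$. We write $\av f$ for the average in $x$, and $P_{\neq}f:=f-\av f$. Throughout,
\[
\delta:=10^{-4},\qquad \sigma:=1+\delta.
\]

\begin{theorem}\label{main}
Let $\alpha\in(0,1)$, $\vartheta\in(0,1/4)$ and $C_0\ge1$. There are $\eps_0,\kappa>0$ with the following property. Suppose that $h_0,h_1$ are supported in $\T\times[-1,1]$, that $g_-$ is supported in $[\vartheta,1-\vartheta]$, and that for some $\eps\le\eps_0$
\begin{equation}\label{data}
|\nabla^jh_0|+|\nabla^jh_1|+|\p_y^jg_-|\le\eps\,C_0^j\,j!^{\sigma}\qquad\text{for all }j\ge0.
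\end{equation}
Then \eqref{euler}--\eqref{beltrami} has a solution $(\bu,g)\in C^\infty(\overline\Omega)$, with $p=-|\bu|^2/2$ and $\bu_3\ge1/4$, such that:

(i) $g$ is supported in $\{\vartheta/2\le y\le1-\vartheta/2\}$, and
\begin{equation}\label{up}
|\bu-U[g_-]|+|g-g_-|\lesssim\eps\,e^{-\kappa|t|}\qquad\text{for }t\le-1.
\end{equation}

(ii) There is $g_+\in C^{100}([0,1])$ such that
\begin{equation}\label{down}
|\bu-U[g_+]|\lesssim\eps\,t^{-99/100}\qquad\text{for }t\ge1.
\end{equation}

(iii) Let $\mu_+:=U_1[g_+]/U_3[g_+]$. There is a continuous $g_\infty(x,y)$ with $\av{g_\infty}=g_+$ and
\begin{equation}\label{scat}
|g(x+t\mu_+(y),y,t)-g_\infty(x,y)|\lesssim\eps^2t^{-1/3}\qquad\text{for }t\ge1.
\end{equation}
Moreover
\begin{equation}\label{loss}
\int_0^1g_-^2U_3[g_-]\,dy-\int_0^1g_+^2U_3[g_+]\,dy=\int_0^1\av{(g_\infty-g_+)^2}U_3[g_+]\,dy.
\end{equation}

(iv) Let $h_0=0$, $h_1=\eps h$ and $g_-=\eps\gamma$, with $h,\gamma$ fixed, $\p_xh\not\equiv0$ and $\gamma\not\equiv0$. Then $P_{\neq}g_\infty\not\equiv0$ for all small $\eps>0$. Hence $U[g_+]\ne U[g_-]$, and $g(\cdot,t)$ converges to $g_+$ weakly but not strongly in $L^2$.
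\end{theorem}

\begin{remark}
(1) The hypothesis $\alpha\neq0$ is essential to the proof. It makes the direction of the flow turn with $y$, and this produces the mixing.

(2) We do not treat nonconstant Bernoulli functions, large deformations or other cross-sections, and we do not prove uniqueness. The Gevrey exponent and the rates have not been optimized.
\end{remark}

\subsection{Main ideas}

\subsubsection{Adapted vector fields}
Let $\mu(y,t)$ be the slope of the mean streamlines and $D=\p_t+\mu\p_x$. We measure Gevrey regularity with the fields $\p_x$, $\p_t$ and
\[
\Gamma=t\p_x+c\,\p_y,\qquad S=t\p_t-c\mu\,\p_y,\qquad c=1/\p_y\mu\ \text{ on the support of }g.
\]
The field $\Gamma$ is standard in linear inviscid damping \cite{WZZ}, and Gevrey norms built from such fields appear in \cite{BHIW}. Adapting the frame to the unknown mean flow, and paying for lost derivatives with a decreasing radius, follow \cite{BM}. From \cite{IJ} we use the fact that an integrable normal velocity keeps the transported quantity away from the walls, so that Gevrey cutoffs are available. We put the cutoff in the coefficient $c$. All four fields are then tangent to the walls and have bounded gradients, so they commute well with the three dimensional Laplacian. With the scaling field $S$, the transport velocity is expressed by good derivatives of the vector potential $A$; see \eqref{null}.

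\subsubsection{Decay without loss of derivatives}
The main point is to prove that $A$ decays like $t^{-3/2}$ in the same norm in which $g$ is bounded. Our radius decreases like $t^{-\delta}$, so derivatives of order $n$ are damped at the rate $n/t$. If $n^\sigma\ll |k|t^{1-\delta}$, where $k$ is the frequency in $x$, decay follows from the identity $t\p_x=\Gamma-c\p_y$. Otherwise the damping is strong and only nearby sources matter. These are small in $H^{-2}$, because the nonlinearity is the divergence of a Reynolds stress. For $\sigma$ close to $1$ this replaces the imbalanced Fourier weights of \cite{BM,IJ}.

\subsubsection{Lack of causality}
All norms are integrated in $t$, and we use degree theory for a truncated problem instead of continuation in $t$. The downstream state $g_+$ is one of the unknowns. It is only known to have finite smoothness, so we mollify it at scale $t^{-\delta}$ to define $\mu$.

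\subsection{Organization}
Section \ref{sec:setup} introduces the truncated problem and states Proposition \ref{boot}, from which we derive the theorem in Section \ref{sec:proof}. The proposition is proved in Sections \ref{sec:g}--\ref{sec:A}. These rely on the calculus of Section \ref{sec:norms} and the elliptic estimates of Section \ref{sec:ell}, which do not depend on them.

\section{The truncated problem and the bootstrap proposition}\label{sec:setup}

Let $\Pi:=\T\times(0,1)\times\R$, $\tau:=(1+t^2)^{1/2}$, $\eta:=1/100$ and $N_0:=16000$, so that $\delta N_0=8/5$. Let $K_j:=[2^{-j}\vartheta,1-2^{-j}\vartheta]$. Fix cutoffs $\zeta_j(y)$ equal to $1$ near $K_j$ and supported in the interior of $K_{j+1}$. All cutoffs are of Gevrey class $\sigma$.

\subsection{Flattening the walls}
Define $\Xi:\Pi\to\Omega$ and a matrix $\cM$ by
\[
\Xi(x,y,t):=\big(x,\ y+(1-\zeta_6)((1-y)h_0+yh_1),\ t\big),\qquad \cM:=\frac{(\nabla\Xi)^T\nabla\Xi}{\det\nabla\Xi}.
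\]
Put $\bu\circ\Xi=(\nabla\Xi)\hat u/\det\nabla\Xi$. When $g$ is supported in $K_1$, the problem becomes $\curl(\cM\hat u)=(\alpha+g)\hat u$, $\dv\hat u=0$, with $\hat u_2=0$ on $\p\Pi$. We look for $\hat u$ in the form
\[
\hat u=u-\nu\be_1,\qquad \nu:=\av{((\cM-\mathrm{Id})u)_1}/\av{\cM_{11}}.
\]
Then $\av{(\cM\hat u-u)_1}=0$, and the equations are
\begin{equation}\label{flat}
\curl u=(\alpha+g)u+\cW u,\qquad \dv u=0,\qquad u_2|_{\p\Pi}=0,
\end{equation}
where $\cW u:=-\curl(\cM\hat u-u)-\alpha\nu\be_1$. The operator $\cW$ is linear and of first order. Its coefficients are Gevrey, of size $O(\eps)$, and supported in $\{|t|\le1,\ y\notin K_6\}$. Also
\begin{equation}\label{Wprop}
\dv\cW u=0,\qquad \av{(\cW u)_2}=0.
\end{equation}

\subsection{The reference flow}
Let $g_+\in C^{N_0}$ be small and supported in $K_2$, and set $\eps_*:=\eps+\|g_+\|_{C^{N_0}}$. Fix a Gevrey function $\varphi$ supported in $[-\vartheta/16,\vartheta/16]$, with integral $1$ and vanishing moments of orders $1,\dots,N_0$. Let $\varphi_t(y):=t^\delta\varphi(t^\delta y)$. Let $\chi_+(t)$ be $0$ for $t\le2$ and $1$ for $t\ge3$. Define
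\begin{gather*}
\bar g:=(1-\chi_+)g_-+\chi_+\,\varphi_t*g_+,\qquad \bar U:=U[\bar g(\cdot,t)],\qquad \bar u:=\bar U-\be_2\int_0^y\p_t\bar U_3,\\
\mu:=\bar u_1/\bar u_3,\qquad c:=\zeta_4/\p_y\mu,\qquad e:=(\alpha+\bar g)\bar u-\curl\bar u.
\end{gather*}
Then $\bar g$ is supported in $K_3$, $\dv\bar u=0$, $\bar u_2|_{\p\Pi}=0$, $\bar u_3\ge1/2$ and $|\p_y\mu|\ge\alpha/2$. Moreover $e=(\p_t\bar u_2,\ (\alpha+\bar g)\bar u_2-\p_t\bar u_1,\ 0)$, so $e_2=0$ at $y=0$.

Let $\cC$ be the class of functions $q(y,t)$ such that
\[
|(\tau\p_t)^i\p_y^jq|\le C^{1+i+j}(i+j)!^{\sigma}\max(1,t)^{\delta(i+j-4)_+}\qquad\text{for all }i,j\ge0.
\]
It is closed under products and under composition with analytic functions. The letter $q$ denotes scalar or matrix valued members of $\cC$ with uniform constants. Expressions such as $q\nabla^{\le1}A$ denote finite sums.

For $i\ge1$ the kernel $(t\p_t)^i\varphi_t$ has vanishing moments of orders $0,\dots,N_0$. Taylor's formula therefore gives
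\[
|(\tau\p_t)^i\p_y^j\bar g|\le\eps_*C^{1+i+j}(i+j)!^\sigma\times
\begin{cases}\max(1,t)^{\delta(j-N_0)_+},&i=0,\\ \tau^{\delta(j-N_0)}\mathbf 1_{t\ge2},&i\ge1.\end{cases}
\]
Together with \eqref{parallel} this shows that
\begin{equation}\label{ref1}
\begin{gathered}
\bar g\in\eps_*\cC,\qquad \bar u,\ 1/\bar u_3,\ \mu,\ 1/\p_y\mu,\ c\in\cC,\\
\p_t\bar g,\ \p_t\bar u,\ \p_t\mu,\ \p_tc,\ \bar u_2,\ e\in\eps_*\tau^{-2.59}\cC.
\end{gathered}
\end{equation}
The same holds after applying up to ten derivatives $\tau\p_t,\p_y$. The functions in the second line vanish for $t\le2$. For $t\ge0$ and $j\le N_0$ we also have, with norms in $y$ and with $\mu_+$ as in Theorem \ref{main},
\begin{equation}\label{ref2}
\begin{gathered}
\|\bar u_3\|_{C^{N_0+1}}\lesssim1,\qquad \|\bar u_2/\bar u_3\|_{C^{N_0+1}}\lesssim\eps_*\tau^{-1-\delta},\\
\|\bar g-g_+\|_{C^j}\lesssim\eps_*\tau^{\delta j-8/5},\qquad \|\bar u-U[g_+]\|_{C^2}+\|\mu-\mu_+\|_{C^2}\lesssim\eps_*\tau^{-3/2}.
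\end{gathered}
\end{equation}

\subsection{The truncated problem}
Let $\cL:=-\Delta-\alpha\curl$, with the boundary conditions
\begin{equation}\label{bc}
\begin{gathered}
A_1=P_{\neq}A_3=\p_yP_{\neq}A_2=0\quad\text{on }\p\Pi,\\
\av{A_2}=\p_y\av{A_3}=0\ \text{ at }y=0,\qquad \p_y\av{A_2}=\av{A_3}=0\ \text{ at }y=1.
\end{gathered}
\end{equation}
Let $T$ be a large integer. Let $\chi_0$ be supported in $[-1,1]$ and equal to $1$ on $[-1/2,1/2]$, and put $\chi:=\chi_0(t/T)$, $\tilde\chi:=\chi_0(t/4T)$. The truncated problem for $A\in H^2(\Pi)$ and $g_+$ is
\begin{equation}\label{trunc}
\begin{aligned}
&u=\bar u+v,\qquad v=\curl B,\qquad B=\chi A,\\
&u\cdot\nabla g=0,\qquad g=g_-\ \text{ for }t\le-T,\\
&\cL A=\tilde\chi F+\cW u,\qquad F:=gu-\bar g\bar u+e,\\
&g_+=\zeta_1\av g(\cdot,4T).
\end{aligned}
\end{equation}
The field $u$ is divergence free and tangent to the walls. Since $F=gu+\alpha\bar u-\curl\bar u$, we have $\dv F=0$. Also $F=0$ for $t\le-T$. If $\chi=\tilde\chi=1$ and $\nabla\dv A=0$, the third line is \eqref{flat}.

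\subsection{Norms and the bootstrap proposition}
Let $D:=\p_t+\mu\p_x$, and let $Z$ denote any of the fields
\[
\p_x,\qquad \p_t,\qquad \Gamma:=t\p_x+c\p_y,\qquad S:=t\p_t-c\mu\p_y.
\]
Then $Z=\tau q\cdot\nabla$. Since $tD=S+\mu\Gamma$ and $\tau^2D=D+t\cdot tD$, we also have $D=\tau^{-1}q\cdot Z$.

We use a large constant $T_0$, a small constant $\lambda_0$ chosen after $T_0$, and three smooth positive functions:
\begin{itemize}
\item $\lambda=\lambda_0\ell$, where $\ell'<0$, $\ell=2-1/|t|$ for $t\le-2$, and $\ell=t^{-\delta}$ for $t\ge2$;
\item $W=W_0(t/T_0)$, where $W_0(s)=e^{-s}$ for $s\le-1$ and $W_0(s)=s^{-1/2-\delta}$ for $s\ge1$;
\item $\omega=\omega_0(t/T_0)$, where $\omega_0'\ge0$, $\omega_0(s)=1$ for $s\le0$, and $\omega_0(s)=s$ for $s\ge2$.
\end{itemize}
For a word $I$ of length $n$ in the four fields, put
\[
f_I:=a_nZ^If,\qquad a_n(t):=W(t)\lambda(t)^n/n!^{\sigma}.
\]
Let $M:=(5T)^4$. Given a weight $\rho=\rho_n(t)$, define
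\[
\|f\|_\rho:=\max_{n=|I|\le M}\|\rho_nf_I\|_{L^2},\qquad
[f]_s:=\max_{n=|I|\le M/2+1}\ \sup_{y\in K_4}\ \frac{\tau^s|f_I|}{(n+1)^{10}W}.
\]
These are taken over $|t|\le4T$ unless another range is indicated. A prime, as in $\|f\|'_\rho$, means that words of length $M$ are omitted. Let $d_*$ be the largest displacement in $y$, for $t\le4T$, of a streamline of $u$ that starts upstream in $K_0$. Set
\[
Q:=\|g_+\|_{C^{N_0}}+\|g-g_-\|_1+\sum_{i=0}^2\|\nabla^iA\|_{\omega^{3(2-i)/4}}+\|v\|_{L^\infty}+d_*.
\]
Implicit constants may depend on $\alpha,\vartheta,C_0,T_0,\lambda_0$, but not on $T$, $\eps$ or $\eps_1$.

\begin{proposition}\label{boot}
Let $\eps\le\eps_1$, with $\eps_1$ sufficiently small, and put $\eps_2:=\eps+\eps_1^2$. Suppose that a smooth solution of \eqref{trunc} satisfies $Q\le\eps_1$. Then
\begin{equation}\label{b1}
Q+\|F\|_1\lesssim\eps_2,\qquad \|g-g_-\|_1\lesssim\eps_1^2.
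\end{equation}
Moreover $\|\nabla\dv A\|_1\lesssim e^{-T/T_0}$ on $t\le T$, and for $|t|\le4T$
\begin{gather}
|v|\lesssim\eps_2\tau^{-1+\eta}\quad(t\ge0),\qquad |v|+|g-g_-|\lesssim\eps_2e^{-|t|/T_0}\quad(t\le0),\label{b2}\\
|(\p_t+\mu_+\p_x)g|\lesssim\eps_1^2\tau^{-4/3}.\label{b3}
\end{gather}
\end{proposition}

\section{Proof of the main theorem}\label{sec:proof}

Take $\eps_1=C_1\eps$, with $C_1$ large and $\eps_0$ small, so that \eqref{b1} gives $Q\le\eps_1/2$.

{\bf Step 1.} We solve \eqref{trunc} by alternating the transport and elliptic equations, as in \cite{GR}. Replace $(h_0,h_1,g_-)$ by $\theta(h_0,h_1,g_-)$, $\theta\in[0,1]$, and let $N:=M+10$. Consider the Banach space of pairs $(A,g_+)$, where $A\in H^N(\Pi\cap\{|t|<4T\})$ satisfies \eqref{bc} and $g_+\in C^{N_0}$ is supported in $K_2$.

If $\|g_+\|_{C^{N_0}}+\|v\|_{L^\infty}<2\eps_1$, the first two lines of \eqref{trunc} define $u,g\in H^{N-1}$ on $|t|\le4T$. Let $\mathcal T_\theta(A,g_+):=(A^*,\zeta_1\av g(4T))$, where
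\[
\cL A^*=\tilde\chi F+\cW(\bar u+\curl A^*).
\]
This is solvable by Lemma \ref{base} and the smallness of $\cW$. Tangential difference quotients and the equation give $A^*\in H^{N+1}$. Thus $\mathcal T$ is compact. By interpolation, $\mathcal T$ and $Q$ are continuous.

Fixed points are smooth, since each application of $\mathcal T_\theta$ gains a derivative. If $Q\le\eps_1$, then $F$ is bounded in $H^M$, because the fields $Z$ span all directions on $K_4$ and $F=e$ outside $K_3$. So such fixed points satisfy $\|A\|_{H^N}\le R-1$ for some $R=R(T)$. By Proposition \ref{boot}, there is no fixed point on the relative boundary of the bounded open set
\[
\{(\theta,A,g_+):\ Q<\eps_1,\ \|A\|_{H^N}<R\}.
\]
At $\theta=0$ we have $g=0$, so $\mathcal T_0(A,g_+)=(A^*(g_+),0)$ with $A^*(0)=0$. For $s\in[0,1]$ the only fixed point of $s\mathcal T_0$ is $0$. Hence the Leray--Schauder degree is $1$, and there is a fixed point at $\theta=1$.

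{\bf Step 2.} By \eqref{b1} and elliptic regularity, every derivative of $A$ and $g$ is $O(\eps)$ on compact subsets of $\overline\Pi$, uniformly for large $T$. The functions $g_+$ are bounded in $C^{N_0}$. Let $T\to\infty$ along a subsequence. In the limit $\nabla\dv A=0$, so we obtain a smooth solution of \eqref{flat}, hence of \eqref{euler}--\eqref{beltrami}. The bound on $d_*$, together with \eqref{b2} and \eqref{ref2}, gives (i) and (ii).

{\bf Step 3.} Integrating \eqref{b3} gives \eqref{scat}, with
\begin{equation}\label{ginf}
g_\infty(x,y)=g_-(y)+\int_\R\big((\p_t+\mu_+\p_x)g\big)(x+t\mu_+,y,t)\,dt.
\end{equation}
The truncated solutions satisfy $|\av g(t)-g_+|\lesssim\eps^2t^{-1/3}$ for $1\le t\le4T$, so $\av{g_\infty}=g_+$. Since $\dv(g^2u)=0$, the integral $\int\av{g^2u_3}\,dy$ does not depend on $t$. Letting $t\to\pm\infty$ gives \eqref{loss}.

{\bf Step 4.} We prove (iv). Let $U:=U[0]$ and $\mu_0:=U_1/U_3$. As $\eps\to0$, the fields $\eps^{-1}(\bu-U)\circ\Xi$ are bounded in $L^\infty$ and locally in $C^2$. Any limit $V$ satisfies
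\[
\curl V-\alpha V=\gamma U,\qquad \dv V=0,\qquad V_2|_{y=0}=0,\qquad V_2|_{y=1}=U(1)\cdot\nabla h.
\]
So $(\Delta+\alpha^2)P_{\neq}V_2=0$. Since $\alpha<1$, the bounded solution is unique. For $k\ne0$ its Fourier transform in $(x,t)$ is
\[
\widetilde V_2(k,y,\xi)=iU_3(1)\big(k\mu_0(1)+\xi\big)\,\widetilde h(k,\xi)\,\frac{\sinh(\beta y)}{\sinh\beta},\qquad \beta^2=k^2+\xi^2-\alpha^2.
\]
Locally $g=\eps\gamma+O(\eps^2)$ in $C^1$, so $u\cdot\nabla g=0$ gives $(\p_t+\mu_+\p_x)g=-\eps\gamma'u_2/U_3+O(\eps^3)$. By \eqref{ginf}, \eqref{b3} and dominated convergence, the $k$-th Fourier coefficient of $\eps^{-2}g_\infty$ tends to
\[
-\gamma'(y)\,U_3(y)^{-1}\,\widetilde V_2(k,y,-k\mu_0(y)).
\]
For some $k\ne0$, the function $\widetilde h(k,\cdot)$ is entire and not identically zero. Since $\mu_0$ is strictly monotone, the limit is not identically zero. The other claims in (iv) follow from \eqref{loss} and \eqref{scat}. \qed

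\section{Improved control of the factor $g$}\label{sec:g}

In Sections \ref{sec:g}--\ref{sec:A} we assume the hypotheses of Proposition \ref{boot}. Since $d_*\le\eps_1$, the function $g$ is supported in $K_1$. Put
\[
\phi:=g-g_-,\qquad f:=g-\bar g.
\]
The function $\bar g-g_-\in\eps_*\cC$ vanishes for $t\le2$, and $W\in L^2(0,\infty)$. So $\|f\|_1\lesssim\|\phi\|_1+\eps_*$.

\begin{lemma}\label{low}
We have
\begin{equation}\label{lowb}
[\phi]_{-\eta}+[f]_{-\eta}+[\nabla^2A]_{-\eta}+[\nabla^{\le1}A]_{1-\eta}+[Z^{\le1}A]_{3/2-\eta}\lesssim\eps_1.
\end{equation}
On $t\le0$ these bounds hold with arbitrary exponents.
\end{lemma}

\begin{proof}
All terms but the fourth are bounded by Lemma \ref{rules} (ii), (iv), as is the fourth for $t\le1$. Let $w=\nabla^{\le1}A$ and $t\ge1$. The identity $t\p_xw=\Gamma w-c\p_yw$ gives $\|P_{\neq}w\|'_{\tau\lambda(n+1)^{-\sigma}}\lesssim\eps_1$. On $K_4$ we have $\av w=qZ^{\le1}\av A$, since $\p_y=c^{-1}\Gamma$ on functions independent of $x$. Now apply Lemma \ref{rules} (iv).
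\end{proof}

\begin{proposition}\label{propg}
We have $\|\phi\|_1\lesssim\eps_1^2$, and \eqref{b3} holds.
\end{proposition}

\begin{proof}
{\bf Step 1.} On $K_4$ we have $\p_y=c^{-1}(\Gamma-t\p_x)$, and so
\[
u\cdot\nabla=\bar u_3D+v_3D+c^{-1}u_2\Gamma+(v_1-\mu v_3-tc^{-1}u_2)\p_x.
\]
From $v=(\p_yB_3-\p_tB_2,\ \p_tB_1-\p_xB_3,\ \p_xB_2-\p_yB_1)$ we get
\begin{equation}\label{null}
v_1-\mu v_3-tc^{-1}v_2=c^{-1}(\Gamma B_3-SB_1)-DB_2.
\end{equation}
Thus $u\cdot\nabla=\bar u_3L$, where
\[
L=D+b\cdot Z,\qquad b=qZ^{\le1}A+\tau^{-1}q\nabla^{\le1}A+\bar b.
\]
Here $\bar b$ denotes members of $\eps_*\tau^{-3/2}\cC$ that vanish for $t\le2$. We claim that
\begin{equation}\label{bb}
[b]_{7/5}+\|b\|_{\rho^*}\lesssim\eps_1,\qquad \rho^*_n:=\omega^{2+2\eta}\tau^{-1}(n+1)^{-1},
\end{equation}
and that $7/5$ may be replaced by any exponent on $t\le0$. The first bound follows from Lemma \ref{low}. In the second, only $ZA$ needs attention. Where $t\ge0$ and $n\le\tau^3$, Lemma \ref{rules} (ii) costs a factor $(n+1)^\sigma/\lambda\lesssim(n+1)\tau^{4\delta}$, and $\|A\|_{\omega^{3/2}}\le\eps_1$ suffices. Elsewhere $\tau\rho_n^*\lesssim1$, and we use $ZA=\tau q\nabla A$.

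{\bf Step 2.} On $K_4$, where $c\,\p_y\mu=1$, we compute
\begin{gather*}
[\p_t,D]=\mu_t\p_x,\qquad [\Gamma,D]=-c_t\p_y,\qquad [S,D]+D=t\mu_t\p_x+(c\mu)_t\p_y,\\
[\p_t,\Gamma]=\p_x+c_t\p_y,\qquad [\p_t,S]=\p_t-(c\mu)_t\p_y,\qquad [S,\Gamma]=\Gamma+tc_t\p_y.
\end{gather*}
By \eqref{ref1}, the fields in the first line have the form $\bar b\cdot Z$, and those in the second have the form $q\cdot Z$. Let $\tilde S:=S+1$, and $\tilde Z:=Z$ for the other fields. Let $\widetilde{\ad}_ZP:=\tilde ZP-PZ$. Summing over subwords $J$, we have
\begin{equation}\label{comm}
LZ^I=\tilde Z^IL-\sum_{\emptyset\ne J\subset I}(\widetilde{\ad}{}^JL)Z^{I\setminus J}.
\end{equation}
On the coefficients of a field $b\cdot Z$, the map $\widetilde{\ad}_Z$ acts as $Z+q$. Hence $\widetilde{\ad}{}^JL=b^J\cdot Z$. By Lemma \ref{rules} (i), the functions $a_{|J|}b^J$ obey the bounds \eqref{bb} in place of $b_J$.

{\bf Step 3.} Let $\gamma_n:=(n+1)/\tau$ for $t\ge0$, and $\gamma_n:=1+n/\tau^2$ for $t\le0$. Define
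\[
\Omega_n:=\frac{\lambda^{2n}}{n!^{2\sigma}}\times
\begin{cases}(1+t)^{-2\delta}(n+1)^{-1},&t\ge0,\\ e^{-2t/T_0}\gamma_n^{-1},&t\le0.\end{cases}
\]
This function is continuous, $\Omega_n\approx a_n^2/\gamma_n$, and $-\Omega_n'\gtrsim a_n^2$. Multiply $u\cdot\nabla Z^I\phi=\bar u_3LZ^I\phi$ by $\Omega_nZ^I\phi$ and integrate over $t\le4T$. Since $\dv u=0$, $u_3\ge1/4$, and $\phi=0$ for $t\le-T$, we obtain
\[
\|\phi_I\|_{L^2}\lesssim\|\gamma_n^{-1}a_nLZ^I\phi\|_{L^2}.
\]

We insert \eqref{comm}. We have $L\phi=-u_2g_-'/\bar u_3$, and $u_2-\bar u_2$ has both forms $qZ^{\le1}A$ and $q\nabla^{\le1}A$. So $\|u_2\|_{1/\gamma}\lesssim\eps_1$, by Step 1 for $t\ge0$ and because $\gamma_n\ge1$ for $t\le0$. The first term of \eqref{comm} therefore contributes $O(\eps\eps_1)$.

The terms with $|J|=j$ are products $(a_jb^J)\phi_{I'}$ with $|I'|=n-j+1$. Their total coefficient is
\begin{equation}\label{coef}
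\binom nj\frac{a_n}{a_ja_{n-j+1}}=\binom nj^{-\delta}\frac{(n-j+1)^\sigma}{W\lambda}.
\end{equation}
For $1\le j\le n/2$ we have $\binom nj\ge2^{j-1}n/j$, so $\sum_j\binom nj^{-\delta}(j+1)^{10}\lesssim n^{-\delta}$. We use the pointwise bound on $a_jb^J$. For $t\ge0$ the resulting factor is $\gamma_n^{-1}n\lambda^{-1}\tau^{-7/5}\lesssim1$, so these terms contribute $O(\eps_1\|\phi\|_1)$. For $j>n/2$ we use $[\phi]_{-\eta}$ and $\|b\|_{\rho^*}$, and the sum converges since $\binom nj\ge2^{n-j}$. On $t\le0$ the pointwise factor absorbs all powers of $\tau$ in both cases. Thus $\|\phi\|_1\lesssim\eps_1^2$.

Finally $(\p_t+\mu_+\p_x)g=-b\cdot Zg+(\mu_+-\mu)\p_x\phi$. So \eqref{b3} follows from \eqref{bb}, \eqref{ref2} and Lemma \ref{low}.
\end{proof}

\section{Improved control of the downstream state $g_+$}\label{sec:mean}

Since $F=f\bar u+gv+e$, Lemmas \ref{rules} and \ref{low} give
\begin{equation}\label{Fb}
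\|F\|_1\lesssim\eps_*+\eps_1^2.
\end{equation}
Let $d:=\dv A$. By \eqref{Wprop}, $-\Delta d=\tilde\chi'F_3$, which is supported in $t\ge2T$. The function $d$ satisfies the boundary conditions imposed on $A_3$ in \eqref{bc}. The Dirichlet conditions are immediate. At $y=0$ we have $\p_y\av d=\Delta\av{A_2}=0$, by the second component of the equation for $A$. Lemma \ref{ell} with the exponential weight now gives
\begin{equation}\label{db}
\|\nabla d\|_1\lesssim\eps_1e^{-T/T_0}\qquad\text{on }t\le T.
\end{equation}

\subsection{The Reynolds stress}
In this subsection $1\le t\le4T$, and $\nabla':=(\p_x,\p_y)$. We write $\cR$ for any function supported in $K_4$ with
\[
\|\cR\|_{\tau^{1.7}}\lesssim\eps_1^2,
\]
and $\cR_0$ for such a function which also satisfies
\[
\|\cR_0\|'_{\tau^{2.7}(n+1)^{-\sigma}}\lesssim\eps_1^2.
\]
Let $\cP$ be the class of sums $q\,\nabla^{\le1}A\,\nabla^{\le1}A$ with $q$ supported in $\{y\in K_4,\ t\le T\}$. By Lemma \ref{rules} (iii) and \eqref{lowb}, every $P\in\cP$ satisfies
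\begin{equation}\label{Pb}
\|P\|_{\tau^{7/4-\eta}}+\|\nabla P\|_1\lesssim\eps_1^2;\qquad\text{also}\quad \|fv\|_{\tau^{1/2}}\lesssim\eps_1^2.
\end{equation}
In particular $P=\cR$ and $\tau^{-1}P=\cR_0$.

\begin{lemma}\label{stress}
There are $P_1,P_2\in\cP$ such that
\begin{equation}\label{rey}
f(v_1-\mu v_3)=\p_tP_1+\nabla'^{\le1}\cR,\qquad fv_2=\p_tP_2+\p_x\cR+\p_y^{\le1}\cR_0.
\end{equation}
\end{lemma}

\begin{proof}
Let $\tilde v:=\curl A$, so that $v=\chi\tilde v+\chi'\be_3\times A$. For $1\le t\le T$ the equation for $A$ reads
\[
\curl\tilde v=\alpha\tilde v+f\bar U+gv+r,\qquad r:=f\bar u_2\be_2+e+\nabla d.
\]
Take the cross product with $v$, which vanishes for $t\ge T$:
\begin{equation}\label{cross}
f\,\bar U\times v=\chi\big[\dv(\tilde v\otimes\tilde v)-\tfrac12\nabla|\tilde v|^2\big]+\chi'(\curl\tilde v-\alpha\tilde v)\times(\be_3\times A)-r\times v.
\end{equation}
The first two components on the left are $-\bar u_3fv_2$ and $\bar u_3f(v_1-\mu v_3)$. We multiply by $\zeta_3/\bar u_3$ and move the coefficients inside the derivatives.

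By \eqref{ref1} and \eqref{db}, $\|r\|_{\tau^{5/2}}+[r]_{5/2-\eta}\lesssim\eps_1$ on $t\le T$. So the last term gives $\cR_0$. Since $\chi'\in\tau^{-1}\cC$, the middle term gives $\nabla^{\le1}(\tau^{-1}\cP)$, which has the required form. The first term gives $\nabla^{\le1}\cP$. This proves the first identity.

The first component of the bracket in \eqref{cross} is
\[
\p_x(\tilde v_1^2-\tfrac12|\tilde v|^2)+\p_y(\tilde v_1\tilde v_2)+\p_t(\tilde v_1\tilde v_3).
\]
A $t$ derivative that falls on a coefficient gains $\tau^{-1}$. So it remains to show that $q\tilde v_1\tilde v_2=\cR_0$ when $q$ is supported in $K_4$. We have
\[
t\tilde v_2=SA_1-\Gamma A_3+c(\mu\p_yA_1+\p_yA_3).
\]
The last term is covered by \eqref{Pb}. For the others, Lemma \ref{rules} (ii), (iii) and \eqref{lowb} give $\|q\tilde v_1ZA\|'_{\tau^2(n+1)^{-\sigma}}\lesssim\eps_1^2$.
\end{proof}

We define the modified unknown
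\begin{equation}\label{Gdef}
G:=fu_3+\bar g_yB_1+\p_xP_1+\p_yP_2.
\end{equation}
The equation $u\cdot\nabla\bar g+\dv(fu)=0$ can be written as
\[
D(fu_3)+\p_x\big(f(v_1-\mu v_3)\big)+\p_y(fv_2)+\p_t(\bar g\bar u_3)+\p_y(g\bar u_2)+\bar g_tv_3+\bar g_yv_2=0.
\]
We substitute \eqref{rey} and $v_2=DB_1-\p_x(\mu B_1+B_3)$. The terms $\bar g_tv_3$ and $\bar g_{yt}B_1$ are $\cR_0$, by \eqref{ref1}. Therefore
\begin{equation}\label{Geq}
DG=\bar g_y\p_x(\mu B_1+B_3)-\p_t(\bar g\bar u_3)-\p_y(g\bar u_2)+\p_x\nabla'^{\le1}\cR+\p_y^{\le2}\cR_0.
\end{equation}

\subsection{The mean flow}

\begin{proposition}\label{propmean}
We have $\eps_*\lesssim\eps_2$. Consequently
\begin{equation}\label{top}
\|F\|_1\lesssim\eps_2,\qquad \max_{|I|\le M}\|A_I\|_{H^2(\Pi)}+\|\nabla^{\le2}A\|_1\lesssim\eps_2,\qquad \|G\|_1\lesssim\eps_2,
\end{equation}
where the last norm is taken on $1\le t\le4T$.
\end{proposition}

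\begin{proof}
Let $w:=\bar u_2/\bar u_3$ and
\[
\Psi:=\av G+\bar g\bar u_3=\av g\bar u_3+\Psi',\qquad \Psi':=\av{fv_3}+\bar g_y\av{B_1}+\p_y\av{P_2}.
\]
By \eqref{ref1} and \eqref{Pb}, $w\Psi'=\p_y^{\le1}\cR_0$. So the average of \eqref{Geq} is
\[
\p_t\Psi+\p_y(w\Psi)=\p_y^{\le2}\av{\cR_0}.
\]
We write $\p_y=c^{-1}\Gamma$ and use the Sobolev and Cauchy--Schwarz inequalities. This gives
\[
\int_1^{4T}\|\av{\cR_0}\|_{C^{N_0+2}}\,dt\lesssim\eps_1^2\,\big\|\tau^{\delta(N_0+3)-2.7}W^{-1}\big\|_{L^2(1,\infty)}\lesssim\eps_1^2,
\]
since the total exponent of $\tau$ is $-0.6+4\delta$. By Proposition \ref{propg} and \eqref{lowb}, $\|\Psi(1)\|_{C^{N_0}}\lesssim\eps_2$. By \eqref{ref2}, $w$ is bounded in $L^1_tC^{N_0+1}_y$. Gronwall's inequality gives $\|\Psi(4T)\|_{C^{N_0}}\lesssim\eps_2$. Since $\Psi(4T)=g_+\bar u_3(4T)$, we conclude that $\eps_*\lesssim\eps_2$.

The bound on $F$ follows from \eqref{Fb}, and the bound on $G$ from \eqref{Gdef} and \eqref{Pb}. On the support of $\cW$ the fields are $\p_x,\p_t,t\p_x,t\p_t$, so the proof of Lemma \ref{rules} (i) gives $\|\cW u\|_1\lesssim\eps$. The bound on $A$ then follows from Lemma \ref{ell}.
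\end{proof}

\section{Improved control of the vector potential $A$}\label{sec:A}

For $r=1,2$ let $H^{-r}$ be the dual of $H^r(\Pi)$. Define
\[
m_n:=\frac{\omega^{3/2}}{1+n/\omega^2},\qquad \Lambda:=\omega^{1/20},\qquad E_r:=H^r+\Lambda^{-1}H^{r-1}\quad(r=1,0,-1).
\]
The spaces $E_r$ carry the usual norm of a sum. For functions of $(x,y)$ supported in $K_4$, let $H^r_{xy}$ denote the Sobolev norms of $\T\times\R$, and let
\[
\|G\|_\Sigma:=\big\|\min(\langle k,\xi\rangle,\Lambda)\,\langle k,\xi\rangle^{-2}\,\widetilde G(k,\xi)\big\|_{L^2_{k,\xi}},\qquad \langle k,\xi\rangle^2:=1+k^2+\xi^2.
\]
Then
\begin{equation}\label{Sig}
\|G\|_{H^{-2}_{xy}}\le\|G\|_\Sigma\le\min\big(\|G\|_{H^{-1}_{xy}},\Lambda\|G\|_{H^{-2}_{xy}}\big),\qquad \|G\|_{E_{-1}}\lesssim\|G\|_{L^2_t\Sigma}.
\end{equation}
For the last bound, split $G$ at frequency $\Lambda(t)$ and multiply both pieces by $\zeta_4$.

Let $A^+:=\chi_+A$ and $G^+:=\chi_+G$, and consider the finite quantities
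\[
\cA:=\max_{|I|\le M}\|m_nA^+_I\|_{E_1},\qquad \cG:=\max_{|I|\le M}\|m_nG^+_I\|_{L^2([2,4T];\Sigma)}.
\]

\begin{proposition}\label{propA}
We have $\cA+\cG\lesssim\eps_2$.
\end{proposition}

This follows from the next two lemmas when $\eps_1$ is small.

\begin{lemma}
We have $\cA\lesssim\cG+\eps_1\cA+\eps_2$.
\end{lemma}

\begin{proof}
We have $F=fu+\bar gv+e$ and
\[
fu=(\mu,0,1)fu_3+\big(f(v_1-\mu v_3),\ fv_2+f\bar u_2,\ 0\big).
\]
By \eqref{rey} and \eqref{Gdef}, it follows that
\[
\cL A^+=\tilde\chi(\mu,0,1)G^++\eps_1q\nabla^{\le1}A^++\nabla^{\le1}\cR+\chi_+\tilde\chi e+F'.
\]
Here $q$ is supported in $K_3$. The term $F'$ is supported in $2\le t\le3$, and $\|F'\|_1\lesssim\eps_2$ by \eqref{top}. Apply Lemma \ref{ell} in the scale $E_r$ with $\rho=m$. We use \eqref{Sig} for the first term and \eqref{dcomm} for the derivatives. For the last three terms we use $m_n\Lambda\lesssim\tau^{1.55}$.
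\end{proof}

\begin{lemma}
We have $\cG\le\frac12\cG+C(\eps_2+\eps_1\cA+\eps_1\cG)$.
\end{lemma}

\begin{proof}
Write $\cS$ for any function supported in $K_4$ with $\|\cS\|_{\tau^{2.59}}\lesssim\eps_2$. By \eqref{Geq}, \eqref{ref1} and Proposition \ref{propmean},
\begin{equation}\label{Gp}
DG^+=\p_xY+\p_x\nabla'^{\le1}\cR+\p_y^{\le2}(\cR_0+\cS),\qquad Y:=\chi\bar g_y(\mu A_1^++A_3^+).
\end{equation}
We apply \eqref{comm} with $D$ in place of $L$ and obtain
\begin{equation}\label{GI}
a_n(\p_t+\mu_+\p_x)Z^IG^+=\p_x(a_n\tilde Z^IY)+N_I+C_I+(\mu_+-\mu)\p_xG_I^+.
\end{equation}
Here $N_I$ is $a_n\tilde Z^I$ applied to the last two terms of \eqref{Gp}, and $C_I$ is the commutator sum. Since $[Z,\nabla']=q\nabla'$, Lemma \ref{rules} (i) gives
\begin{equation}\label{NI}
\|\tau^{1.7}N_I\|_{L^2_tH^{-2}_{xy}}\lesssim\eps_2,\qquad \|\tau^{2.59}(n+1)^{-\sigma}\av{N_I}\|_{L^2_tH^{-2}_{xy}}\lesssim\eps_2\quad(n<M).
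\end{equation}
Lemma \ref{iter} and the computation \eqref{coef} give
\begin{equation}\label{CI}
\|m_n\tau^{3/2-\delta}(n+1)^{-1}C_I\|_{L^2_tH^{-2}_{xy}}\lesssim\eps_1\cG.
\end{equation}
By the definition of $\cA$, we can write $m_na_n\tilde Z^IY=Y^a+Y^b$, with both terms supported in $K_4$ and
\begin{equation}\label{Yab}
\|Y^a\|_{H^1}+\|\Lambda Y^b\|_{L^2}\lesssim\eps_1\cA.
\end{equation}

For $2\le s\le t$ the definitions give
\begin{equation}\label{ratio}
\frac{(a_nm_n\Lambda)(t)}{(a_nm_n\Lambda)(s)}\lesssim\Big(\frac st\Big)^{1/2+\delta(n+1)-\kappa_n},\qquad
\kappa_n:=\begin{cases}1.55,&n<10^6,\\3.55,&n\ge10^6.\end{cases}
\end{equation}
We combine this with Hardy's inequality
\begin{equation}\label{hardy}
\Big\|\int_2^t(s/t)^{1/2+\beta}H(s)\,ds\Big\|_{L^2_t}\le\beta^{-1}\|tH\|_{L^2_t},\qquad\beta>0.
\end{equation}

Fix $I$. We split $m_nG_I^+$ according to $t$ and the frequency $k$ in $x$. Where $n>t^4$ we have $m_n\lesssim1$, and \eqref{top} gives a contribution $O(\eps_2)$. From now on $n\le t^4$, so that $n<M$.

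{\bf Case 1: $|k|t\lambda>8(n+1)^\sigma$.} On the $k$-th mode,
\[
ikt\,G_I^+=(n+1)^\sigma\lambda^{-1}G^+_{\Gamma I}-c\,\p_yG_I^+.
\]
By \eqref{Sig} and interpolation,
\[
\|c\,\p_yG_I^+\|_\Sigma\lesssim\Lambda\|G_I^+\|_{H^{-1}_{xy}}\lesssim\Lambda\|G_I^+\|_\Sigma^{1/2}\|G_I^+\|_{L^2_{xy}}^{1/2}.
\]
Hence, on this mode,
\[
\|G_I^+\|_\Sigma\le\tfrac14\|G^+_{\Gamma I}\|_\Sigma+Ct^{-2}\Lambda^2\|G_I^+\|_{L^2_{xy}}.
\]
Since $m_n\le2m_{n+1}$ and $m_n\Lambda^2\lesssim t^2$, the contribution is at most $\frac12\cG+C\eps_2$.

{\bf Case 2: $k\ne0$ and $|k|t\lambda\le8(n+1)^\sigma$.} Since $n\le t^4$, we have
\begin{equation}\label{dyn}
1\le|k|\lesssim(n+1)\,t^{5\delta-1}.
\end{equation}
If $n<10^6$, then $t\lesssim1$ and \eqref{top} applies. Let $n\ge10^6$. We solve \eqref{GI} by Duhamel's formula from $t=2$, where $G^+$ vanishes.

Multiplication by $e^{-ik(t-s)\mu_+}$ has norm $O((1+t-s)^2)$ on the $k$-th mode of $H^{-2}_{xy}$. Using $s/t\le e^{-(t-s)/t}$ and \eqref{dyn}, we get
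\[
(1+t-s)^2(s/t)^{\delta n/4}\lesssim(1+t/n)^2\lesssim t^{10\delta}.
\]
Since $\delta n\ge100$, the exponent in \eqref{ratio} is large enough to supply this factor, to replace $t^{10\delta}$ by $s^{10\delta}$, and to apply \eqref{hardy} with $\beta=\delta n/4$. So a source $H$ in \eqref{GI} contributes at most
\[
C\|m_n\Lambda\tau^{1+10\delta}(n+1)^{-1}H\|_{L^2_tH^{-2}_{xy}}.
\]
By \eqref{CI}, the term $C_I$ contributes $O(\eps_1\cG)$. So does $(\mu_+-\mu)\p_xG_I^+$, by \eqref{ref2} and $|k|\lesssim n+1$. By \eqref{dyn} we may also insert the factor $(n+1)s^{5\delta-1}\gtrsim1$ in the integral. Thus $N_I$ contributes at most $C\|m_n\Lambda\tau^{15\delta}N_I\|_{L^2_tH^{-2}_{xy}}\lesssim\eps_2$.

We estimate the contribution of $Y^b$ in $L^2$. By \eqref{dyn} and \eqref{hardy}, it is at most $C\|\tau^{5\delta}Y^b\|_{L^2}\lesssim\eps_1\cA$.

For $Y^a$ we use a smoothing estimate of Kato type \cite{Kato}, and only the bound $(a_nm_n)(t)\lesssim(a_nm_n)(s)$. Let $\widehat Y(s,k,\xi)$ be the Fourier transform of $Y^a$ in the variables $(x,\mu_+(y))$. The transform of its contribution is bounded by a multiple of
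\[
|k|\int_\R|\widehat Y(s,k,\xi+k(t-s))|\,ds\lesssim\Phi_k(\xi+kt),\qquad
\Phi_k(z)^2:=\int_\R\langle k,z-ks\rangle^2|\widehat Y(s,k,z-ks)|^2ds.
\]
Here we used the Cauchy--Schwarz inequality and $\int_\R\langle k,z-ks\rangle^{-2}ds\le\pi/k^2$. The same integral gives
\[
\sum_{k\ne0}\iint\frac{\Phi_k(\xi+kt)^2}{\langle k,\xi\rangle^2}\,d\xi\,dt\lesssim\sum_{k\neq0}\|\Phi_k\|_{L^2}^2\lesssim\|Y^a\|_{H^1}^2.
\]
By \eqref{Sig} and \eqref{Yab}, the contribution of $Y^a$ is $O(\eps_1\cA)$.

{\bf Case 3: $k=0$ and $n\ge15600$.} The only sources are $\av{N_I}$ and $\av{C_I}$, and $\delta(n+1)-\kappa_n\gtrsim n+1$. By \eqref{ratio} and \eqref{hardy}, the contribution is at most
\[
C\|m_n\Lambda\tau(n+1)^{-1}\av{N_I+C_I}\|_{L^2_tH^{-2}_{xy}}\lesssim\eps_2+\eps_1\cG.
\]
We used \eqref{NI}, \eqref{CI} and $m_n\lesssim\tau^{3/2+2\delta}(n+1)^{-\delta}$.

{\bf Case 4: $k=0$ and $n<15600$.} Let $G_0:=\av{G^+}$. On functions independent of $x$ and supported in $K_4$, we have $\p_y=c^{-1}\Gamma$ and $t\p_t=S+\mu\Gamma$. So we can pass between the two families of derivatives, and each derivative of a coefficient costs at most $\tau^\delta$. It suffices to prove that
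\begin{equation}\label{zero}
\|\tau^{1.55-\delta(i+j)}W(t\p_t)^i\p_y^jG_0\|_{L^2}\lesssim\eps_2\qquad\text{for }i+j<15600.
\end{equation}
For the same indices, the average of \eqref{Gp} gives
\[
\|\tau^{2.58-\delta(i+j)}W(t\p_t)^i\p_y^j\p_tG_0\|_{L^2}\lesssim\eps_2.
\]
This implies \eqref{zero} for $i\ge1$. For $i=0$ we integrate backward from $t=4T$, where $G_0=(g_+-\bar g)\bar u_3$. Since $\delta(j+1)\le1.56$, the Cauchy--Schwarz inequality and \eqref{ref2} give $\|\p_y^jG_0(t)\|_{L^2_y}\lesssim\eps_2\tau^{\delta j-1.57}$. This proves \eqref{zero}.
\end{proof}

\subsection{Proof of Proposition \ref{boot}}
Since $E_1\subset L^2$, Proposition \ref{propA} and \eqref{top} give $\|m_nA_I\|_{L^2(\Pi)}\lesssim\eps_2$. For $n\ge2$, write the last two letters of $Z^I$ as $\tau^2q\nabla^{\le2}$. Then \eqref{top} gives $\|(n/\tau)^2A_I\|_{L^2(\Pi)}\lesssim\eps_2$. Since $m_n+(n/\tau)^2\gtrsim\omega^{3/2}$ for $t\ge0$, and $\omega=1$ for $t\le0$, we get $\|\omega^{3/2}A_I\|_{L^2(\Pi)}\lesssim\eps_2$. Interpolation on unit intervals in $t$ gives
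\[
\|\omega^{3/4}A_I\|_{H^1}\lesssim\|\omega^{3/2}A_I\|_{L^2}^{1/2}\|A_I\|_{H^2}^{1/2}\lesssim\eps_2.
\]
So $\|\nabla A\|_{\omega^{3/4}}\lesssim\eps_2$, by Lemma \ref{ell}.

Lemma \ref{low} now holds with $\eps_2$ in place of $\eps_1$. In particular $|u_2|\lesssim\eps_2\tau^{-7/5}$ on $K_4$, so $d_*\lesssim\eps_2$.

It remains to prove \eqref{b2}. The bound on $g-g_-$ follows from Lemma \ref{rules} (iv). For $t\le2$, the bound on $v$ follows from \eqref{top} and the Sobolev inequality with one derivative in $y$ and two in $(x,t)$. For $t\ge2$ and $y\in K_4$ it is contained in \eqref{lowb}. For $t\ge1$ and $y\notin K_3$ we have $\cL A=\tilde\chi e$. The $L^2$ norm of $A$ on a unit interval in $t$ is $O(\eps_2\tau^{-1+\delta})$, so local elliptic regularity gives the bound for $y\notin K_4$. Together with Propositions \ref{propg} and \ref{propmean} and with \eqref{db}, this completes the proof. \qed

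\section{The main norms: basic properties}\label{sec:norms}

\begin{lemma}\label{iter}
Let $P_1,\dots,P_j$ be first order matrix operators in $\tau\p_t,\p_y$ with coefficients in $\cC$, and let $q\in\cC$. Then
\[
|\nabla^{\le4}(P_1\cdots P_jq)|\le C(C\omega^\delta)^jj!^\sigma.
\]
\end{lemma}

\begin{proof}
Each term of the Leibniz expansion is a product of derivatives of members of $\cC$, of total order at most $j+4$. So the powers of $\max(1,t)$ contribute at most $\max(1,t)^{\delta j}$. With these removed, the claim is the usual Cauchy estimate. The majorant norms $\sum_\beta r^{|\beta|}|\beta|!^{-\sigma}|\p^\beta q|$ are submultiplicative, and a derivative costs $C(r-r')^{-\sigma}$ when the radius drops from $r$ to $r'$. We halve the radius in $j+4$ equal steps.
\end{proof}

All weights $\rho$ used above satisfy $\rho_n\lesssim(1+|n-j|)^C\rho_j$, and $\rho_n\lesssim\rho_j$ for $n/2\le j\le n+1$.

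\begin{lemma}\label{rules}
Let $\lambda_0$ be small.

(i) We have $\|\tau^sqf\|_\rho\lesssim\|f\|_{\tau^s\rho}$ and $[\tau^sqf]_r\lesssim[f]_{r+s}$. This remains true if each letter $Z$ on the left is replaced by $Z+q$. It also holds with $L^2_tH^r_{xy}$, $|r|\le2$, in place of $L^2$, and for the spaces and weights of Lemma \ref{ell}.

(ii) We have $\|Zf\|'_{\rho\lambda(n+1)^{-\sigma}}\lesssim\|f\|_\rho$.

(iii) On $y\in K_4$ we have $\|f_1f_2\|_\rho\lesssim[f_1]_{s_1}\|f_2\|_{\rho\tau^{-s_1}}+[f_2]_{s_2}\|f_1\|_{\rho\tau^{-s_2}}$, and likewise for the primed norms.

(iv) We have $[f]_{s-10\delta}\lesssim\|f\|'_{\omega^s(n+1)^{-3}}$. For $t\le0$, the factor $\tau^{s-10\delta}$ in the left-hand side may be replaced by $e^{|t|/T_0}$.
\end{lemma}

\begin{proof}
We have $\binom nja_n/a_{n-j}=\binom nj^{-\delta}\lambda^j/j!^\sigma$ and $\lambda\omega^\delta\lesssim\lambda_0$. By Lemma \ref{iter}, the terms of $(qf)_I$ in which $j$ letters fall on $q$ have coefficients of total $C^2$ norm at most $C(C\lambda_0)^j$. The same holds for the ratios of weights, up to a power of $j+1$. Summing in $j$ proves (i). For the variants, use $Z\tau^s=\tau^s(Z+q)$ as operators, and $(Z+q)^If=\sum_{J\subset I}\big((Z+q)^J\mathrm{Id}\big)Z^{I\setminus J}f$.

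Part (ii) is the identity $a_n=a_{n+1}(n+1)^\sigma/\lambda$.

For (iii), note that $\binom nja_n/(a_ja_{n-j})=\binom nj^{-\delta}/W$. We bound the factor with fewer derivatives pointwise. Since $\binom nj\ge2^{\min(j,n-j)}$, the sum converges.

For (iv), fix $t$ and use the coordinates $(x-t\mu,\mu)$ on $\T\times K_4$. Their coordinate fields are $\p_x$ and $\Gamma$. So $\sup_{x,y}|w|\lesssim\|Z^{\le2}w\|_{L^2_{xy}}$. Next, $\frac d{dt}\|w\|^2_{L^2_{xy}}=2(w,Dw)$ and $D=\tau^{-1}q\cdot Z$. For $t\ge0$ the weight $\Omega:=\omega^sa_n$ satisfies $\tau|\Omega'|\lesssim(n+1)\Omega$. Therefore
\[
\sup_{t\ge0}\tau^{1/2}\|\Omega w\|_{L^2_{xy}}\lesssim(n+1)\|\Omega Z^{\le1}w\|_{L^2}.
\]
For $t\le0$ the same holds without $\tau^{1/2}$. We take $w=Z^{\le2}Z^If$. The three extra letters cost $(n+1)^{3\sigma}\lambda^{-3}$. Finally $\tau^{1/2}W\approx\tau^{-\delta}$ for $t\ge0$, and $W\approx e^{|t|/T_0}$ for $t\le0$.
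\end{proof}

\section{Weighted elliptic estimates}\label{sec:ell}

In this section norms are taken over all of $\Pi$.

\begin{lemma}\label{base}
With the conditions \eqref{bc}, $\cL^{-1}$ is bounded from $H^{r-2}$ to $H^r$ for $r=0,1,2$. If $T_0$ is large, it is bounded from $E_{-1}$ to $E_1$, uniformly in $T_0$. For a smooth compactly supported source, the solution and its derivatives decay like $e^{-\kappa_0|t|}$, with $\kappa_0=\kappa_0(\alpha)>0$. The same holds for the scalar operator $-\Delta$ with the conditions imposed on $A_3$.
\end{lemma}

\begin{proof}
Each Fourier mode of each component satisfies a Dirichlet or Neumann condition on each wall, and each zero mode vanishes on at least one wall. Hence $\|A\|_{L^2}\le\|\nabla A\|_{L^2}$. On each wall and for each mode, either $A_2=0$ or $A_1=A_3=0$. Hence $\|\curl A\|_{L^2}^2+\|\dv A\|_{L^2}^2=\|\nabla A\|_{L^2}^2$. Since $A_1=0$ on the walls, $\curl$ is symmetric. So $\cL$ is self-adjoint, and
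\[
(\cL A,A)\ge(1-\alpha)\|\nabla A\|_{L^2}^2.
\]
This gives the case $r=1$. Regularity for the Laplacian gives $r=2$, and duality gives $r=0$. Conjugation by a weight whose logarithmic derivative is small in $C^3$ changes $\cL$ by a small operator. This gives the exponential decay, and the bound from $\Lambda^{-1}H^{-2}$ to $\Lambda^{-1}L^2$.
\end{proof}

Let $(X_2,X_1,X_0)$ be either $(H^2,H^1,L^2)$ or $(E_1,E_0,E_{-1})$. Let $\rho$ be one of $1$, $\omega^{3/4}$, $m_n$, or the exponential weight $\rho_0((t-T)/T_0)$. Here $\rho_0>0$ is smooth, with $\rho_0(s)=1$ for $s\le0$ and $\rho_0(s)=e^{-s}$ for $s\ge1$. Write $\|f\|_{\rho,X}:=\max_{|I|\le M}\|\rho_nf_I\|_X$. Let $\p$ denote any of the tangential fields $\p_x,\p_t,\zeta_5\p_y$. These map $X_r$ to $X_{r-1}$, and $C^2$ functions are multipliers on each $X_r$.

\begin{lemma}\label{ell}
Let $f$ and $A$ be smooth and decay as in Lemma \ref{base}, and let $A$ satisfy \eqref{bc}. If $T_0$ is large and then $\lambda_0$ is small, we have, for $r=1,2$,
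\begin{equation}\label{dcomm}
\max_I\|\rho_n(\p f)_I-\p(\rho_nf_I)\|_{X_{r-1}}\le\big(C/T_0+C(T_0)\lambda_0\big)\|f\|_{\rho,X_r},
\end{equation}
with $C$ independent of $T_0$ and $\lambda_0$. Moreover
\begin{equation}\label{ellb}
\|A\|_{\rho,X_2}\lesssim\|\cL A\|_{\rho,X_0},\qquad \|\nabla^rf\|_\rho\lesssim\|f\|_{\rho,H^r}.
\end{equation}
The first bound in \eqref{ellb} also holds for the scalar problem.
\end{lemma}

\begin{proof}
All norms are finite once $T_0>2/\kappa_0$. Let $\mathcal N:=\max_{I,\p}\|\rho_na_n\p Z^If\|_{X_{r-1}}$. We have
\[
\p_t(\rho_nf_I)-\rho_na_n\p_tZ^If=\big(\p_t\log(\rho_nW)\big)\rho_nf_I+n(\ell'/\ell)\rho_na_nZ^If.
\]
The first coefficient is $O(1/T_0)$ in $C^2$, uniformly in $n$. In the second term, write the first letter of $Z^I$ as $\tau q\cdot\p$. The function $\tau\ell'/\ell$ is bounded in $C^2$, and $na_n/a_{n-1}=\lambda n^{-\delta}$. So this term is $O(\lambda_0\mathcal N)$. It follows that $\mathcal N\lesssim\|f\|_{\rho,X_r}$.

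Next, $[Z,\p]=q\cdot\p$ and
\[
Z^I\p f-\p Z^If=\sum_{\emptyset\ne J\subset I}(\ad^J\p)Z^{I\setminus J}f.
\]
Lemma \ref{iter} bounds the coefficients of $\ad^J\p$. As in Lemma \ref{rules} (i), the weighted sum is at most $C\sum_{j\ge1}(j+1)^C(C\lambda_0)^j\mathcal N=O(\lambda_0\mathcal N)$. This proves \eqref{dcomm}.

The operators $\p_y-\zeta_5\p_y$ and $\p_y^2-(\zeta_5\p_y)^2$ act only in $y$, and their coefficients vanish near the support of $c$. So they commute with all the fields $Z$ and all the weights. Applying \eqref{dcomm} once or twice gives the second bound in \eqref{ellb}, and also
\[
\|\cL(\rho_nA_I)-\rho_n(\cL A)_I\|_{X_0}\le\big(C/T_0+C(T_0)\lambda_0\big)\|A\|_{\rho,X_2}.
\]
The fields $Z$ preserve the Fourier modes in $x$, and near the walls they involve only $t$, $\p_x$ and $\p_t$. So $\rho_nA_I$ satisfies \eqref{bc}. We apply Lemma \ref{base} and absorb the error. The scalar case is identical.
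\end{proof}

\end{document}
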